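\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathcal F}}
\def\M{{\mathcal M}}
\def\J{{\mathcal J}}
\def\T{{\mathcal T}}
\def\OO{{\mathcal O}}
\def\e{{\mathbf e}}
\def\GT{Gr^{\mbox{\tiny TNN}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\supp}{supp}

\title[Real regular KP solutions on singular curves]{Real regular KP solutions on singular spectral curves: classification from a single instant of time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
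We solve the reality and regularity problem for all rank one algebraic--geometric solutions of the Kadomtsev--Petviashvili equations, with no restriction on the singularities of the spectral curve. A solution which is real and has no poles in the $(x,y)$--plane at one instant is real, smooth and bounded at all times. For KP--II this happens exactly when the normalization of the curve is an $\mathtt M$--curve and the conditions at the singular points are given by one point of a totally non--negative Grassmannian on each oval, subject to a parity rule. For KP--I it happens exactly when the normalization is a separating real curve and the solution is given by a positive Gram determinant over a regular finite--gap background. In both cases the solution is a limit of real regular finite--gap solutions on smooth curves of a fixed genus. This answers a question of S.P.~Novikov for arbitrary singular curves. The main tool is a theorem of Hurwitz type: a real zero of a KP $\tau$--function survives every small real perturbation.
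\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Algebraic curves generate complex meromorphic solutions \cite{Kr1,SW} of the Kadomtsev--Petviashvili equation
\begin{equation}\label{eq:KP}
(-4u_t+6uu_x+u_{xxx})_x+3\alpha^2u_{yy}=0,
\end{equation}
where $\alpha=1$ for KP--II and $\alpha=i$ for KP--I. Applications require real solutions without poles, and the problem of selecting them has been solved in two extreme cases. For smooth curves, Dubrovin and Natanzon \cite{DN} found the data whose solutions are real and regular for all real times of the hierarchy. The curve must be an $\mathtt M$--curve for KP--II and a separating real curve for KP--I. For real KP--II multi--line solitons, whose curves are rational, Kodama and Williams \cite{KW} proved that regularity for all $t$ forces the soliton data into the totally non--negative Grassmannian $\GT(k,n)$. The sufficiency of that condition goes back to \cite{Mal}.

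S.P.~Novikov asked whether real regular degenerate solutions can be reached from real regular finite--gap ones. Abenda and Grinevich \cite{AG1,AG2,AG3} showed that this is so for multi--line solitons, using rational components glued along Postnikov's networks \cite{Pos}; see also \cite{IK}. General singular curves may have positive geometric genus, cusps and non--real branches. They produce solitons on quasi--periodic backgrounds \cite{Kod,Nak,SF}, lumps \cite{CZ,Lit} and lump chains \cite{LGZZ}. The regularity conditions given for such solutions in these works are sufficient ones.

Here we treat all curves, all rank one torsion--free sheaves and both equations. The only hypothesis is that $u$ is real and has no poles on \textbf{one} plane $t=t_0$. Our results, collected in Theorem~\ref{theo:main}, are the following.
\begin{enumerate}
\item The solution is then real, smooth and bounded for all $t$. Thus real singularities can neither appear nor disappear completely under the KP flow.
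\item For KP--II the normalization of the curve is an $\mathtt M$--curve. All branches of the singular points are real, no cusps occur, and no condition links two different ovals. The conditions on each oval form a point of a totally non--negative Grassmannian.
\item For KP--I the normalization is separating, no branch of a singular point is real, and $u$ is given by the Gram formula (\ref{eq:gram}) with a positive semidefinite constant matrix.
\item Novikov's question has a positive answer for all these solutions, with smooth curves of a fixed genus.
\end{enumerate}
To our knowledge the first statement is new already for multi--line solitons, where the proof in \cite{KW} uses the contour plots at $t\ll0$.

Several classical ideas enter the proof. Formula (\ref{eq:CM}) is a summed, local form of the Calogero--Moser equations for the poles \cite{AMM,Kr2}. Counting zeros on ovals and integrating over the boundary of a half of the curve are the usual ways of proving that the conditions of \cite{DN} are sufficient. The link between the sign of the Cauchy kernel and separating curves is known for smooth curves \cite{Fay,Vin}. The idea of realizing a totally non--negative matrix by attached copies of $\mathbb{CP}^1$ is that of \cite{AG1,AG2}.

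\smallskip
\paragraph{\textbf{Outline of the proof}}
Suppose that a cluster of complex zeros of $\tau$ lies close to the real $x$--axis. The sum $h$ of the imaginary parts of those in the upper half--plane satisfies $-\alpha^2h_{yy}\ge ch^{-3}$. This inequality shows that regularity on a plane is a \emph{closed} condition on the spectral data. The data on a given curve form a compact space. Hence the regular ones stay at a positive distance from the theta divisor, and all real flows preserve them.

These flows fill out a connected real subgroup of the generalized Jacobian. We may therefore test regularity by moving divisor points and by rescaling the conditions at the singular points. For KP--II the test is a lower bound on numbers of sign changes, which leads to total non--negativity. For KP--I it fixes the sign of the Cauchy kernel on each half of the curve.

\smallskip
\paragraph{\textbf{Plan of the paper}}
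Section~\ref{sec:data} recalls the solutions attached to singular curves. Section~\ref{sec:main} introduces positive data and states the main theorem. Section~\ref{sec:zeros} studies real zeros of $\tau$--functions, and Section~\ref{sec:proof} completes the proof. Section~\ref{sec:example} checks the single--time statement by hand in $Gr(2,4)$. The Appendix lists the facts on total positivity that we use.

\smallskip
\noindent\textbf{Notations:}
\begin{enumerate}
\item $[n]=\{1,\dots,n\}$.
\item $\vec t=(t_1,t_2,\dots)$ has finitely many non--zero complex entries, with $t_1=x$, $t_2=\alpha y$, $t_3=t$, and $\theta(\zeta,\vec t)=\sum_jt_j\zeta^j$.
\item $\T_\alpha=\{\vec t:\ t_j\in\alpha^{j-1}\R\}$ is the space of \emph{real times}.
\item If $\sigma$ is an antiholomorphic involution of a curve $\Gamma$, its fixed set is $\Gamma_\R$. We put $h^*=\overline{h\circ\sigma}$ for functions and $\omega^*=\overline{\sigma^*\omega}$ for differentials.
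\end{enumerate}

\section{KP solutions on singular spectral curves}\label{sec:data}

\subsection{Spectral data and the Baker--Akhiezer function}

We always work on the normalization. Let $\Gamma$ be a compact connected Riemann surface of genus $g$, let $P_0\in\Gamma$, and let $1/\zeta$ be a local parameter at $P_0$.

\begin{definition}\label{def:data}\textbf{Spectral data.}
Spectral data $m=(\F,V)$ consist of an effective divisor $N$ on $\Gamma\setminus\{P_0\}$, possibly zero, a line bundle $\F$ of degree $g-1+k$, and a subspace $V$ of codimension $k$ in the space of jets $\F|_N=H^0(\F/\F(-N))$. A section is \emph{admissible} if it is holomorphic near $\supp N$ and its jet lies in $V$. We denote by $W(m)$ the space of admissible meromorphic sections with no poles outside $P_0$.
\end{definition}

Fix a frame $\e$ of $\F$ near $P_0$. The Baker--Akhiezer function is the admissible holomorphic section over $\Gamma\setminus\{P_0\}$ with expansion
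\[
\psi(\vec t)=e^{\theta(\zeta,\vec t)}\bigl(1+\chi_1(\vec t)\zeta^{-1}+\cdots\bigr)\,\zeta\e .
\]
Put $u_m=-2\partial_x\chi_1$. Then $u(x,y,t)=u_m(x,\alpha y,t,0,\dots)$ solves (\ref{eq:KP}).

\begin{remark}\textbf{Singular curves.}
Let $\F'$ be a rank one torsion--free sheaf with $\chi(\F')=0$ on an integral projective curve with a smooth marked point, and let $\pi$ be the normalization map. Then $\F'$ is the sheaf of admissible sections of $\F=\pi^*\F'/\mathrm{torsion}$, with $N$ the conductor. Conversely, any spectral data arise in this way on the curve obtained by contracting the subscheme $N$ to a point. So Definition~\ref{def:data} describes all rank one algebraic--geometric solutions \cite[\S6]{SW}. The multi--line soliton with phases $\kappa_1,\dots,\kappa_n$ and $k\times n$ matrix $A$ corresponds to $\Gamma=\mathbb{CP}^1$, $N=\kappa_1+\dots+\kappa_n$, $\F=\OO((k-1)P_0)$ and $V=\ker A$.
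\end{remark}

Data $m,m'$ are \emph{equivalent} if a meromorphic bundle map $\F\to\F'$, holomorphic and invertible at $P_0$, takes $W(m)$ onto $W(m')$. By Riemann--Roch, $W(m)$ realizes all admissible jets, of any order, at any finite set of points other than $P_0$. Hence an equivalence matches the admissibility conditions and preserves $u_m$.

For instance, we may enlarge $N$ and replace $V$ by its preimage. If all of $V$ vanishes at a point $Q\in\supp N$, we may replace $\F$ and $N$ by $\F(-Q)$ and $N-Q$. After finitely many steps of the second kind, $W(m)$ generates $\F$ outside $P_0$. We then call the data \emph{reduced}.

A change of parameter $\zeta\mapsto\zeta+O(\zeta^{-2})$ does not affect $u(x,y,t)$. Indeed, when $t_j=0$ for $j\ge4$, it changes $\chi_1$ by a term independent of $x$.

The \emph{dual data} are $m^\vee=(K_\Gamma\otimes\F^{-1}(N),V^\perp)$, where $V^\perp$ is the annihilator of $V$ for the sum of residues over $\supp N$. Among meromorphic sections, $W(m)$ and $W(m^\vee)$ are each other's annihilators for the residue at $P_0$. The differential $\psi_m(\vec t)\psi_{m^\vee}(-\vec t)$ has no residue at $P_0$, which gives
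\begin{equation}\label{eq:dual}
u_{m^\vee}(\vec t)=u_m(-\vec t).
\end{equation}

\subsection{The KP flows on the space of spectral data}

Fix $\Gamma,P_0,\zeta,N$ and $k$. The isomorphism classes of data form a Grassmann bundle $\M$ over $\mathrm{Pic}^{g-1+k}(\Gamma)$, so $\M$ is \textbf{compact}. Let $\Theta\subset\M$ be the closed set of data which have a non--zero admissible section holomorphic on all of $\Gamma$. Since $h^0(\F)\ge k$,
\begin{equation}\label{eq:theta}
m\notin\Theta\iff H^0(\F)\to\F|_N/V\ \text{ is bijective}.
\end{equation}
By Serre duality this property holds for $m$ if and only if it holds for $m^\vee$.

The generalized Jacobian $\J$ is the group of degree zero line bundles with a trivialization along $N$. It is a connected commutative Lie group with Lie algebra $H^1(\OO(-N))$, and it acts on $\M$ by tensor product. It contains $\OO(D)$ for every degree zero divisor $D$ disjoint from $N$. It also contains elements acting by $(\F,V)\mapsto(\F,hV)$, where $h$ is any invertible jet of a function along $N$.

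Let $E(\vec t)\in\J$ be the bundle whose sections are the functions $f$ holomorphic outside $P_0$ such that $e^{-\theta}f$ is holomorphic at $P_0$. The map $\vec t\mapsto E(\vec t)$ is the exponential of the coboundary map from principal parts at $P_0$ to $H^1(\OO(-N))$. This coboundary map is onto, because $H^1(\OO(nP_0-N))=0$ for large $n$. Therefore \textbf{every element of $\J$ has the form $E(\vec t)$}. We write $\vec t\cdot m$ for the action of $E(\vec t)$.

\begin{proposition}\label{prop:tau}\textbf{The $\tau$--function} \cite[\S\S3--6, 8]{SW}.
Each $m\in\M$ has a $\tau$--function $\tau_m(\vec t)$, entire in any finite set of times and defined up to the exponential of an affine function, with the following properties.
\begin{enumerate}
\item $\tau_m(\vec t)=0$ if and only if $\vec t\cdot m\in\Theta$. At other times $\psi$ exists and is unique, and $u_m=2\partial_x^2\log\tau_m$. One may take $\tau_{\vec s\cdot m}(\vec t)=\tau_m(\vec s+\vec t)$.
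\item The function $\Phi=\log\tau_m$ satisfies Hirota's equation
\begin{equation}\label{eq:hirota}
\Phi_{xxxx}+6\Phi_{xx}^2+3\Phi_{t_2t_2}-4\Phi_{xt_3}=0 .
\end{equation}
\item\label{it:nonzero} $\tau_m(x,0,0,\dots)$ does not vanish identically.
\item The Lax operator $L=\partial_x+\frac12u_m\partial_x^{-1}+\cdots$, defined by $L\psi=\zeta\psi$, satisfies $\partial_{t_2}L=[\partial_x^2+u_m,L]$.
\item If $m_\nu\to m$, then suitably normalized $\tau_{m_\nu}$ converge to $\tau_m$ locally uniformly. The coefficients of $L$ and all their derivatives are the values at $\vec t\cdot m$ of continuous functions on $\M\setminus\Theta$.
\end{enumerate}
\end{proposition}

For the last item, note that all data near $(\F,V)$ have the form $\vec s\cdot(\F,V')$ with $\vec s$ small and $V'$ close to $V$. The function $\tau_{(\F,V')}$ is linear in the Pl\"ucker coordinates of $V'$, and $L$ does not depend on the normalization of $\tau$.

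We say that $u_m$ is \emph{regular} at $\vec t$ if $\vec t\cdot m\notin\Theta$. By item (\ref{it:nonzero}), this means exactly that $u_m$, as a function of $x$, has no pole there.

\section{Real regular algebraic--geometric solutions: the main theorem}\label{sec:main}

Let $\sigma$ be an antiholomorphic involution of $\Gamma$ such that
\begin{equation}\label{eq:sigma}
\sigma P_0=P_0,\qquad \zeta^*=\alpha^2\zeta .
\end{equation}
Then $\theta^*=\alpha^2\theta$ for $\vec t\in\T_\alpha$. By Harnack's inequality $\Gamma_\R$ consists of at most $g+1$ ovals, and $\Gamma$ is an $\mathtt M$--curve if there are exactly $g+1$. The curve is \emph{separating} if $\Gamma\setminus\Gamma_\R$ is disconnected. In that case $\Gamma\setminus\Gamma_\R$ consists of two halves $\Gamma_\pm$ exchanged by $\sigma$.

A \emph{Hermitian pairing} on a line bundle is a non--zero map which assigns to two meromorphic sections a meromorphic differential $\langle w,w'\rangle$, is linear over $\C(\Gamma)$ in $w$, and satisfies $\langle w',w\rangle=\langle w,w'\rangle^*$. Its value near $Q$ depends on $w$ near $Q$ and on $w'$ near $\sigma Q$. It is \emph{non--degenerate} at $Q$ if local frames at $Q$ and $\sigma Q$ give a differential with neither a zero nor a pole at $Q$.

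\begin{definition}\label{def:real}\textbf{Real data.}
The data $m$ are \emph{real} if there is an involution (\ref{eq:sigma}) with $\sigma N=N$ and the following holds.
\begin{enumerate}
\item For $\alpha=1$: $\sigma$ lifts to an antilinear involution of $\F$ preserving $V$.
\item For $\alpha=i$: $\F$ has a Hermitian pairing, non--degenerate at $P_0$, such that a meromorphic section $w$ lies in $W(m)$ if and only if $\Res_{P_0}\langle w,w'\rangle=0$ for all $w'\in W(m)$.
\end{enumerate}
\end{definition}

In the second case $w'\mapsto\langle\cdot,w'\rangle$ is an equivalence between the complex conjugate of $m$ and $m^\vee$. In particular the pairing is non--degenerate outside $\supp N$. In both cases $u_m$ is real on $\T_\alpha$, by (\ref{eq:dual}) when $\alpha=i$, and real times preserve the class of real data.

\subsection{Positive data for KP--II}

The \emph{parity} of a real line bundle on an oval is the number, modulo $2$, of zeros and poles of a real meromorphic section on that oval.

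\begin{definition}\label{def:posII}\textbf{Positive data, $\alpha=1$.}
Let $\Gamma$ be an $\mathtt M$--curve satisfying (\ref{eq:sigma}), with ovals $\Omega_0\ni P_0,\Omega_1,\dots,\Omega_g$, and let $\F$ be a real line bundle. Cut each oval at one point, $\Omega_0$ being cut at $P_0$, and choose a real trivialization of $\F$ on each resulting interval. On the $j$-th interval take $n_j\ge0$ points in their natural order and a point $[A_j]\in\GT(k_j,n_j)$, $0\le k_j\le n_j$. Let $N$ be the sum of the chosen points and $V=\bigoplus_j\ker A_j$, so that $\deg\F=g-1+\sum_jk_j$. These data are \emph{positive} if the parity of $\F$ on $\Omega_j$ is $k_j+1$ for every $j\in[g]$.
\end{definition}

For $N=0$ this says that $\F(P_0)$ is given by a divisor with one point on each of $\Omega_1,\dots,\Omega_g$, which is the condition of \cite{DN}. For $g=0$ it is the condition of \cite{KW}.

\begin{lemma}\label{lem:suffII}
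Positive data for KP--II are regular at all real times.
\end{lemma}
\begin{proof}
Real times preserve positivity, so it suffices to show that $m\notin\Theta$. If $m\in\Theta$, there is a non--zero real admissible holomorphic section. By Lemma~\ref{lem:GK} it has at least $k_j$ zeros on $\Omega_j$, counted with multiplicity. By the parity rule it has at least $k_j+1$ zeros there for $j\ge1$. The total exceeds $\deg\F$.
\end{proof}

\subsection{Positive data for KP--I}

\begin{definition}\label{def:posI}\textbf{Positive data, $\alpha=i$.}
Let $\Gamma$ be a separating curve satisfying (\ref{eq:sigma}), and let $\Gamma_+$ be the half on which $\mathrm{Re}\,\zeta>0$ near $P_0$. Let $\F_0$ be a line bundle with an everywhere non--degenerate Hermitian pairing such that $\langle w,w\rangle\ge0$ along the oriented boundary $\partial\Gamma_+$. In particular $\deg\F_0=g-1$. Let $p_1,\dots,p_r$ be linearly independent principal parts of sections of $\F_0$, each supported at finitely many points of $\Gamma_-$. For $w$ holomorphic on $\Gamma_+$ put
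\[
\ell_j(w)=2\pi i\sum_{Q\in\Gamma_+}\Res_Q\langle w,p_j\rangle .
\]
Given a Hermitian $r\times r$ matrix $C$, let $W$ consist of the meromorphic sections $w$ of $\F_0$ whose principal part on $\Gamma\setminus\{P_0\}$ has the form $\sum_lc_lp_l$ with
\begin{equation}\label{eq:condI}
\ell_j(w)+\sum_lC_{jl}c_l=0,\qquad j\in[r].
\end{equation}
The data with $W(m)=W$ are \emph{positive} if $C$ is positive semidefinite.
\end{definition}

The case $r=0$ is that of \cite{DN}. We denote the corresponding solution and Baker--Akhiezer function by $u_0$ and $\psi_0$.

\begin{lemma}\label{lem:gram}\textbf{The Gram formula.}
Let $C$ be any Hermitian matrix and let $\vec t\in\T_i$. There is a unique section $f_l$ of $\F_0\otimes E(\vec t)$ with principal part $p_l$ and no other poles. The matrix $M_{jl}(\vec t)=\ell_j(f_l)$ is positive definite. Moreover $\vec t\cdot m\in\Theta$ if and only if $\det(C+M(\vec t))=0$, and
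\begin{equation}\label{eq:gram}
u_m=u_0+2\partial_x^2\log\det\bigl(C+M(\vec t)\bigr).
\end{equation}
In particular, positive data give solutions which are real and regular at all real times.
\end{lemma}
\begin{proof}
The pairing extends to $\F_0\otimes E(\vec t)$ because $\theta^*=-\theta$. A holomorphic section $w$ of this bundle satisfies $\int_{\partial\Gamma_+}\langle w,w\rangle=0$, so $w=0$. Hence $H^0=H^1=0$, and $f_l$ and $\psi_0$ exist and are unique. By the residue theorem $M_{jl}=\int_{\partial\Gamma_+}\langle f_l,f_j\rangle$, which is the Gram matrix of independent sections. The section $\sum c_lf_l$ satisfies (\ref{eq:condI}) exactly when $(C+M)c=0$.

Put $\varphi_j=\ell_j(\psi_0)$. Then $\psi=\psi_0+\sum c_lf_l$ with $c=-(C+M)^{-1}\varphi$. Write $f_l=e^\theta(\beta_l\zeta^{-1}+\cdots)\zeta\e$ near $P_0$. The section $\partial_xf_l$ has no poles outside $P_0$, so $\partial_xf_l=\beta_l\psi_0$ and $\partial_xM_{jl}=\varphi_j\beta_l$. Thus passing from $\psi_0$ to $\psi$ adds $\sum\beta_lc_l=-\partial_x\log\det(C+M)$ to $\chi_1$.
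\end{proof}

\subsection{The classification}

\begin{theorem}\label{theo:main}\textbf{Real regular solutions on arbitrary spectral curves.}
Let $\alpha\in\{1,i\}$, and let $u(x,y,t)$ be the solution of (\ref{eq:KP}) given by arbitrary complex spectral data. The following are equivalent.
\begin{enumerate}
\item[(a)] For one real $t_0$, the function $u(\cdot,\cdot,t_0)$ is real and regular on $\R^2$.
\item[(b)] $u$ is real and regular on $\R^3$, and $u$ and each of its derivatives are bounded there.
\item[(c)] After a change of parameter $\zeta\mapsto\zeta+O(\zeta^{-2})$, the data are equivalent to positive data.
\item[(d)] $u$ is a limit, locally uniformly on $\R^3$, of finite--gap solutions given by positive data with $N=0$ on smooth curves of one fixed genus.
\end{enumerate}
For positive data, $u_m$ is real, regular and bounded on all of $\T_\alpha$.
\end{theorem}

Clearly (b) and (d) each imply (a). The implication (c)$\Rightarrow$(b) and the last assertion follow from Lemmas~\ref{lem:suffII} and \ref{lem:gram} and Proposition~\ref{prop:alltimes}. We prove (a)$\Rightarrow$(c) and (c)$\Rightarrow$(d) in Section~\ref{sec:proof}. Here are two consequences in genus zero.

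\begin{corollary}\label{cor:sol}\textbf{KP--II solitons.}
Let $\kappa_1<\dots<\kappa_n$, let $A$ be a real $k\times n$ matrix of rank $k$ with maximal minors $\Delta_I(A)$, and let
\begin{equation}\label{eq:soltau}
\tau=\sum_{|I|=k}\Delta_I(A)\prod_{j<l\in I}(\kappa_l-\kappa_j)\,\exp\sum_{j\in I}\theta_j,\qquad \theta_j=\theta(\kappa_j,\vec t).
\end{equation}
If $\tau(x,y,t_0,0,\dots)\ne0$ on $\R^2$ for a single real $t_0$, then $[A]\in\GT(k,n)$.
\end{corollary}
\begin{proof}
The data are real, so $\tau\ne0$ on $\T_1$ by Proposition~\ref{prop:alltimes}. The differences $\theta_j-\theta_1$ take arbitrary real values, so each non--zero term of (\ref{eq:soltau}) dominates somewhere. Hence all non--zero minors have the same sign.
\end{proof}

\begin{corollary}\textbf{KP--I solutions with rational normalization.}
Let $\Gamma=\mathbb{CP}^1$ with affine coordinate $\zeta$. The KP--I solutions satisfying {\rm(a)} are exactly the functions
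\[
u=2\partial_x^2\log\det\Bigl(C_{jl}+\int_{-\infty}^x\varphi_j\overline{\varphi_l}\,dx\Bigr)_{j,l\in[r]},\qquad C\ge0,
\]
where the $\varphi_j$ are linearly independent finite combinations of the functions $\partial_\kappa^ne^{\kappa x+i\kappa^2y+\kappa^3t}$ with $n\ge0$ and $\mathrm{Re}\,\kappa>0$.
\end{corollary}
\begin{proof}
Here $\sigma$ is antiaffine, so $\sigma\zeta=-\bar\zeta$ and no change of parameter is needed. We may take $\F_0=\OO(-P_0)$ and $\langle w,w'\rangle=\frac{i}{2\pi}ww'^*d\zeta$. For $p=(\zeta+\bar\kappa)^{-1}$ one finds $\ell(w)=w(\kappa)$ and $f=e^{\theta(\zeta)+\overline{\theta(\kappa)}}/(\zeta+\bar\kappa)$. Differentiating in $\kappa,\bar\kappa$ and taking linear combinations gives $M_{jl}=\int_{-\infty}^x\varphi_j\overline{\varphi_l}\,dx$.
\end{proof}

\begin{remark}\textbf{Scope.}
The proof uses the compactness of $\M$. We make no claim about solutions of higher rank or about arbitrary points of the Sato Grassmannian. The genus obtained in (d) need not be minimal.
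\end{remark}

\section{Real zeros of the $\tau$--function}\label{sec:zeros}

\subsection{A theorem of Hurwitz type}

A limit of positive analytic functions may well have zeros. This cannot happen for $\tau$--functions, even when positivity is known only on a piece of the $(x,y)$--plane.

\begin{theorem}\label{theo:hurwitz}\textbf{Persistence of real zeros.}
Let $\tau_\nu\to\tau$ uniformly in a neighbourhood of $0\in\C^3$, where the $\tau_\nu$ are holomorphic and $\log\tau_\nu$ satisfies (\ref{eq:hirota}). Assume that $\tau(x,0,0)\not\equiv0$. Assume also that $\tau_\nu\ne0$ and $\partial_x^2\log\tau_\nu$ is real at the points $(x,\alpha y,0)$, for all $(x,y)$ in a fixed neighbourhood of $0\in\R^2$. Then $\tau(0)\ne0$.
\end{theorem}
\begin{proof}
Suppose that $\tau(\cdot,0,0)$ has a zero of order $d\ge1$ at $0$. Fix a small $\rho>0$ such that it has no other zero in $|x|\le3\rho$. Let $0<\varepsilon<\rho$. There is $\delta>0$ such that, for $|y|\le\delta$ and large $\nu$, the function $\tau_\nu(\cdot,\alpha y,0)$ has exactly $d$ zeros in $|x|\le3\rho$, all lying in $|x|<\varepsilon$.

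Put $\Phi=\log\tau_\nu$. Since $\Phi_{xx}$ is real and finite on the real axis, these zeros are non--real and symmetric, with multiplicities. So $d=2p$. Let $x_1,\dots,x_p$ be the zeros in the upper half--plane, and write
\[
\Phi_{xx}=f+\tilde f+R,\qquad f=-\sum_j(x-x_j)^{-2},\qquad \tilde f=-\sum_j(x-\bar x_j)^{-2}.
\]
The function $R$ is holomorphic in $|x|\le3\rho$ and uniformly bounded on $|x|=3\rho$. Therefore $R'$ is bounded in $|x|\le\rho$ by a constant independent of $\nu$, $y$ and $\varepsilon$.

Let $\gamma$ be the boundary of the upper half of the disc $|x|\le\rho$. The sum
\[
S(y)=\sum_jx_j=\frac1{2\pi i}\oint_\gamma x\,\Phi_x\,dx
\]
is analytic in $y$, and integration by parts gives $S''=-\frac1{2\pi i}\oint_\gamma\Phi_{yy}\,dx$. Now integrate (\ref{eq:hirota}) over $\gamma$. The first and last terms are $x$--derivatives of single--valued functions and drop out, while $\Phi_{t_2t_2}=\alpha^2\Phi_{yy}$. In $\Phi_{xx}^2$ only the term $2f(\tilde f+R)$ contributes, because the residues of $f^2$ add up to zero. We obtain
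\begin{equation}\label{eq:CM}
\alpha^2S''=-8\sum_{j,l}(x_j-\bar x_l)^{-3}-4\sum_jR'(x_j).
\end{equation}
For $\mathrm{Im}\,z>0$ we have $z^{-3}=\frac i2\int_0^\infty s^2e^{isz}ds$. Hence $h=\mathrm{Im}\,S$ satisfies
\begin{equation}\label{eq:h}
-\alpha^2h''=4I+O(1),\qquad I=\int_0^\infty s^2|Z(s)|^2ds,\qquad Z(s)=\sum_je^{isx_j}.
\end{equation}

By Newton's identities, the first $p$ power sums of $p$ complex numbers vanish only if all the numbers vanish. For $0\le s\le1/h$ the numbers $e^{isx_j}$ lie in the compact annulus $e^{-1}\le|z|\le1$. So $\sum_{n=1}^p|Z(ns)|^2\ge c_p$ for these $s$, where $c_p>0$ depends only on $p$. Multiplying by $s^2$ and integrating over $[0,1/h]$, we get
\[
\frac{c_p}{3h^3}\le\sum_{n=1}^pn^{-3}I\le2I .
\]
Since $0<h\le p\varepsilon$, we can now fix $\varepsilon$ so small that (\ref{eq:h}) gives
\[
-\alpha^2h''\ge c\,h^{-3}\qquad\text{for }|y|\le\delta,
\]
with $c>0$ and $\delta$ independent of $\nu$.

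In particular $h$ is concave or convex on $[-\delta,\delta]$. It follows that $|h'|\le B:=2p\varepsilon/\delta$ for $|y|\le\delta/2$, and therefore
\[
c\int_{-\delta/2}^{\delta/2}\frac{dy}{(h(0)+B|y|)^3}\le\int_{-\delta/2}^{\delta/2}|h''|\,dy\le2B .
\]
As $\nu\to\infty$, the zeros at $y=0$ tend to $0$. So $h(0)\to0$ and the left--hand side tends to infinity, a contradiction.
\end{proof}

\subsection{From one instant to all times}

\begin{proposition}\label{prop:alltimes}
Suppose that $u_m$ is real on $\T_\alpha$ wherever it is defined, and regular at $(x,\alpha y,0,\dots)$ for all $(x,y)\in\R^2$. Then $u_m$ is regular on all of $\T_\alpha$, and $u_m$ and each of its derivatives are bounded there.
\end{proposition}
\begin{proof}
Let $\mathcal R\subset\M$ be the set of data satisfying both hypotheses. The first hypothesis is a closed condition by Proposition~\ref{prop:tau}. The second passes to limits of points of $\mathcal R$ by Theorem~\ref{theo:hurwitz}, applied at each point of the plane. So $\mathcal R$ is compact. It is disjoint from $\Theta$ and invariant under real translations in $x$ and $y$.

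Fix $n$, and consider real times $\vec s$ with $s_j=0$ for $j>n$. By compactness, $\vec s\cdot\mathcal R$ is disjoint from $\Theta$ for all sufficiently small $\vec s$. For such $\vec s$, for $m\in\mathcal R$ and for real $x,y$,
\[
(x,\alpha y,0,\dots)\cdot(\vec s\cdot m)=\vec s\cdot\bigl((x,\alpha y,0,\dots)\cdot m\bigr)\notin\Theta .
\]
Thus $\vec s\cdot\mathcal R\subset\mathcal R$. By iteration $\mathcal R$ is invariant under $\T_\alpha$. The bounds hold because $u_m$ and its derivatives are given by continuous functions on $\mathcal R$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

In Sections \ref{sec:reality}--\ref{sec:KPI} we assume (a). Real times preserve positivity, so we may take $t_0=0$.

\subsection{Reality of the spectral data}\label{sec:reality}

\begin{lemma}\label{lem:rigid}\textbf{The potential determines the data.}
Let $m$ and $m'$ be data over $(\Gamma,P_0,\zeta)$ and $(\Gamma',P_0',\zeta')$, both regular at $\vec t=0$, and suppose that $u_m(t_1,t_2,0,\dots)=u_{m'}(t_1,t_2,0,\dots)$. Then there is an isomorphism $\phi:(\Gamma,P_0)\to(\Gamma',P_0')$ such that $\zeta'\circ\phi=\zeta+O(\zeta^{-2})$ and $\phi^*m'$ is equivalent to $m$.
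\end{lemma}
\begin{proof}
Let $L,L'$ be the Lax operators at $\vec t=(x,t_2,0,\dots)$. We first show that $L'=f(L)$ for a formal series $f(\zeta)=\zeta+\sum_{j\ge2}c_j\zeta^{-j}$ with constant coefficients. Suppose that constants have been found such that
\[
R=L'-L-\sum_{2\le l<j}c_lL^{-l}=a\,\partial_x^{-j}+b\,\partial_x^{-j-1}+\cdots .
\]
This holds for $j=2$. The equation $\partial_{t_2}R=[\partial_x^2+u_m,R]$ gives $a_x=0$ and $2b_x=\partial_{t_2}a$. In particular $b$ is affine in $x$.

Fix $t_2$. By compactness there are $x_\nu\to\infty$ along which $\vec t\cdot m$ and $\vec t\cdot m'$ both converge. By Proposition~\ref{prop:tau}(\ref{it:nonzero}), after adding one constant to all $x_\nu$, neither limit lies on its theta divisor. Then $b$ is bounded along $x_\nu$, so $\partial_{t_2}a=0$. Hence $a$ is a constant $c_j$, and the induction continues.

Now put $t_2=0$, and regard $\psi,\psi'$ as formal series in the frames $\zeta\e,\zeta'\e'$. Both $\psi(x,\zeta)$ and $\psi'(x,f(\zeta))$ have the form $e^{x\zeta}(1+O(\zeta^{-1}))$ and are eigenfunctions of $L'$ with eigenvalue $f(\zeta)$. So they differ by a factor $c(\zeta)=1+O(\zeta^{-1})$ independent of $x$. The derivatives $\partial_x^j\psi$ at $x=0$ form a basis of $W(m)$, and likewise for $m'$. Hence the substitution $\zeta'=f(\zeta)$ takes $W(m')$ onto $c\,W(m)$.

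The ratios of elements of $W(m)$ exhaust $\C(\Gamma)$, and likewise for $m'$. The substitution therefore gives an isomorphism of function fields which preserves orders at the marked points. It is induced by an isomorphism $\phi$ with $\zeta'\circ\phi=f(\zeta)$. The series $c$ is a ratio of two meromorphic sections and provides the equivalence.
\end{proof}

\begin{proposition}\label{prop:real}
After a change $\zeta\mapsto\zeta+O(\zeta^{-2})$, the data $m$ are equivalent to reduced real data.
\end{proposition}
\begin{proof}
We may assume that $m$ is reduced. For $\alpha=1$ let $m'$ be the complex conjugate of $m$, with parameter $\bar\zeta$. For $\alpha=i$ let $m'$ be the complex conjugate of $m^\vee$, with parameter $-\bar\zeta$. In both cases $u_{m'}=\overline{u_m}$ on $\T_\alpha$, by (\ref{eq:dual}) when $\alpha=i$. So Lemma~\ref{lem:rigid} gives an antiholomorphic automorphism $\sigma$ of $(\Gamma,P_0)$ with $\overline{\zeta\circ\sigma}=\alpha^2\zeta+O(\zeta^{-2})$.

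Then $\zeta\circ\sigma^2=\zeta+O(\zeta^{-2})$. This forces $\sigma^2=\mathrm{id}$, because $\sigma^2$ has finite order if $g\ge1$ and is affine if $g=0$. Replacing $\zeta$ by $(\zeta+\alpha^2\zeta^*)/2$, we obtain (\ref{eq:sigma}). We also enlarge $N$ so that $\sigma N=N$.

Note that a meromorphic function $h$ which is finite at $P_0$ and satisfies $hW(m)\subset W(m)$ is constant. Indeed, $h^nw$ has no poles outside $P_0$ for any $n$ and any $w\in W(m)$.

For $\alpha=1$ the equivalence is an antilinear map on meromorphic sections which covers $\sigma$ and preserves $W(m)$. Since $m$ is reduced, it is an automorphism of $\F$. Its square is constant, and evaluation on the fibre at $P_0$ shows that this constant is positive. After rescaling we get the required involution.

For $\alpha=i$ the equivalence gives a sesquilinear pairing $\langle w,w'\rangle$, non--degenerate at $P_0$, for which $W(m)$ is its own left and right annihilator. The pairing $\langle w',w\rangle^*$ has the same properties, and it equals $h\langle w,w'\rangle$ for a meromorphic function $h$. Comparing annihilators gives $hW(m)=W(m)$, so $h$ is constant. Taking adjoints twice gives $|h|=1$. A constant multiple of the pairing is then Hermitian.
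\end{proof}

From now on $m$ is reduced and real. By Proposition~\ref{prop:alltimes},
\begin{equation}\label{eq:orbit}
\vec t\cdot m\notin\Theta\qquad\text{for all }\vec t\in\T_\alpha .
\end{equation}
We denote by $E\mapsto E^*$ the antiholomorphic involution of $\J$ induced by $\sigma$.

\subsection{KP--II: counting sign changes}

Let $\Omega_0\ni P_0,\Omega_1,\dots,\Omega_s$ be the ovals of $\Gamma$, so $s\le g$. Cut them at points outside $\supp N$ and trivialize $\F$ as in Definition~\ref{def:posII}. A \emph{gap} is a component of $\Gamma_\R\setminus\supp N$ not containing $P_0$. Let $w\in W(m)$ be real, non--zero, and without zeros on $\supp N$. Call a gap \emph{odd} if $w$ has an odd number of zeros in it, counted with multiplicity.

\begin{lemma}\label{lem:gaps}
Every such $w$ has at least $g+k$ odd gaps.
\end{lemma}
\begin{proof}
Let $D$ be the divisor of $w$ and let $\nu$ be the number of odd gaps. We deform $D$ through $\sigma$--invariant divisors disjoint from $N$. A pair $Q+\sigma Q$ can be moved to $2P_0$ by moving $Q$ along a path avoiding $N$. Two points in one gap can be brought together, and then they form such a pair. Real points outside the gaps can be moved to $P_0$ along $\Omega_0$. We arrive at
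\[
D'=(\text{one point in each odd gap})+(g-1+k-\nu)P_0 .
\]
The class $\OO(D'-D)$ lies in the identity component of the subgroup $\{E=E^*\}$ of $\J$. The Lie algebra of this subgroup is spanned by real principal parts at $P_0$, so $\OO(D'-D)=E(\vec t)$ with $\vec t\in\T_1$. The section $w\otimes1$ of $\F(D'-D)$ is admissible and has divisor $D'$. By (\ref{eq:orbit}) the divisor $D'$ is not effective, that is, $\nu\ge g+k$.
\end{proof}

Number the real points of $\supp N$ as $Q_1,\dots,Q_n$, oval after oval and in their natural order on each cut oval. Let $V_0\subset\R^n$ be the space of values at these points of the real elements of $V$. Its codimension $k'$ is at most $k$, with equality only if $V$ is the full preimage of $V_0\otimes\C$.

Since $m$ is reduced, no coordinate vanishes identically on $V_0$. Moreover, every $v\in V_0$ without zero entries has the same signs as some $w$ to which Lemma~\ref{lem:gaps} applies. Let $v^j$ be the block of $v$ belonging to $\Omega_j$ and let $\var(v^j)$ be its number of sign changes, zero for an empty block. The number of odd gaps is $\var(v^0)$ on $\Omega_0$, and it is at most $\var(v^j)+1$ on $\Omega_j$ for $j\ge1$.

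Call an index $l\in[n]$ \emph{bound} if, on $V_0$, the coordinate $v_l$ is a linear function of $v_1,\dots,v_{l-1}$, and \emph{free} otherwise. There are $k'$ bound indices, and the free entries are coordinates on $V_0$. Call $v\in V_0$ \emph{economical} if it has no zero entries and each free entry which is not the first of its block has the sign of the preceding entry. Such vectors form a non--empty open set: choose the free entries one at a time, generically within the sign rule.

\smallskip
\textbf{Step 1: the curve is an $\mathtt M$--curve.}
Within its blocks, an economical vector changes sign only at bound indices. Lemma~\ref{lem:gaps} gives
\[
g+k\le\sum_j\var(v^j)+s\le k'+s\le k+g .
\]
So all these inequalities are equalities. From $s=g$ we see that $\Gamma$ is an $\mathtt M$--curve. From $k'=k$ we see that admissibility involves only the values at $Q_1,\dots,Q_n$, so we may take $N=Q_1+\dots+Q_n$. Moreover, for every economical vector:
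\begin{enumerate}
\item[(i)] no bound entry is the first of its block, and each bound entry has the sign opposite to the preceding entry;
\item[(ii)] there are exactly $\var(v^j)+1$ odd gaps on $\Omega_j$, $j\in[g]$.
\end{enumerate}

\textbf{Step 2: no condition links two ovals.}
Suppose that some bound entry $v_l$, expressed through the free entries, involves a free entry of an earlier block. Take the first such $l$ in its block. Write $v_l=\lambda'+\lambda''$, where the linear form $\lambda'\not\equiv0$ involves the earlier blocks and $\lambda''$ involves the block of $l$.

Take an economical vector with $\lambda'\ne0$. Multiply the free entries of the block of $l$ which precede $l$ by a small generic $\varepsilon$ of either sign. All entries of this block preceding $l$ are then multiplied by $\varepsilon$, so the sign rule still holds up to $l$, while $v_l$ has the sign of $\lambda'$. Choose the sign of $\varepsilon$ so that $v_{l-1}$ has this sign too, and choose the later free entries by the sign rule. The resulting economical vector contradicts (i).

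Hence $V_0=\bigoplus_jV^j$, where $V^j\subset\R^{n_j}$ belongs to the $j$-th block. Let $k_j$ be its codimension.

\smallskip
\textbf{Step 3: parity and total non--negativity.}
By (i), an economical vector has $\var(v^j)=k_j$. By (ii), the parity of $\F$ on $\Omega_j$ is $k_j+1$ for $j\in[g]$. Now replace the block $v^j$ by any vector of $V^j$ without zero entries. By Lemma~\ref{lem:gaps} the number of odd gaps on $\Omega_j$ cannot decrease, so the new block has at least $k_j$ sign changes. By Lemma~\ref{lem:GK}, $V^j=\ker A_j$ with $[A_j]\in\GT(k_j,n_j)$. This proves (c) for KP--II.

\subsection{KP--I: the sign of the Cauchy kernel}\label{sec:KPI}

Every $E\in\J$ equals $E(\vec t)$ for some complex $\vec t$. Then $E^*=E(\vec t\,')$ with $t_j'=(-1)^j\bar t_j$, and $\vec t-\vec t\,'\in\T_i$. By (\ref{eq:orbit}), no element $E\otimes(E^*)^{-1}$ moves $m$ into $\Theta$. In particular
\begin{equation}\label{eq:tests}
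(\F(\sigma Q-Q),V)\notin\Theta,\qquad (\F,(h/h^*)V)\notin\Theta
\end{equation}
for all $Q\notin\supp N$ and all invertible jets $h$ along $N$.

Since $m$ is reduced, the map $w'\mapsto\langle\cdot,w'\rangle$ takes local sections of $\F$ to local sections of $K_\Gamma\otimes\F^{-1}(N)$. Therefore
\[
[v,v']=\sum_{Q\in\supp N}\Res_Q\langle v,v'\rangle
\]
is a well--defined Hermitian form on $\F|_N$. It vanishes on $V\times V$.

\smallskip
\textbf{Step 1: the curve is separating.}
Let $Q\notin\Gamma_\R\cup\supp N$. By (\ref{eq:theta}) there is an admissible section $w_Q$, unique up to a factor, whose only singularity is a simple pole at $\sigma Q$. By (\ref{eq:tests}), $w_Q(Q)\ne0$. So $\langle w_Q,w_Q\rangle$ has simple poles at $Q$ and $\sigma Q$, with complex conjugate residues. Its other poles lie in $\supp N$, and their residues add up to zero. Hence
\[
\varrho(Q)=2\pi i\Res_Q\langle w_Q,w_Q\rangle
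\]
is real and non--zero. Its sign is independent of the normalization of $w_Q$ and is locally constant in $Q$.

Near a real point outside $\supp N$ choose a frame $\e_0$ and a coordinate $q$ with $q^*=q$ and $\langle\e_0,\e_0\rangle=dq$. If $a=q(Q)$, we may take $w_Q=\bigl((q-\bar a)^{-1}+O(1)\bigr)\e_0$. The remainder is uniformly bounded, since by (\ref{eq:theta}) it depends holomorphically on the position of the pole, also for real positions. Therefore
\[
\varrho(Q)=\frac{\pi}{\mathrm{Im}\,a}+O(1).
\]
Thus $\varrho$ takes both signs, and $\Gamma\setminus\Gamma_\R$ is disconnected. Let $\Gamma_+$ be the half where $\varrho>0$. It is locally given by $\mathrm{Im}\,q>0$, so $\langle w,w\rangle\ge0$ along $\partial\Gamma_+$ for all $w$. Changing the sign of the pairing if necessary, we may assume that $\mathrm{Re}\,\zeta>0$ on $\Gamma_+$ near $P_0$.

\smallskip
\textbf{Step 2: there are no conditions at real points.}
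Let $Q_0\in\Gamma_\R\cap\supp N$. By Step 1, $\langle w,w\rangle$ does not change sign at $Q_0$, so it has even order there. Hence there are a local meromorphic section $\e_0$ and a real coordinate $q$ centred at $Q_0$ with $\langle\e_0,\e_0\rangle=dq$. Let $\mu$ be the integer such that $q^{-\mu}\e_0$ is a frame of $\F$.

Consider a meromorphic section which is $O(q^\mu)\e_0$ at $Q_0$, vanishes to high order at the other points of $\supp N$, and has no further poles outside $P_0$. Its pairing with any element of $W(m)$ has no poles outside $P_0$, so it lies in $W(m)$. It follows that $\mu\ge0$, and that $V$ contains the space $U$ of jets which are $O(q^\mu)\e_0$ at $Q_0$ and zero elsewhere. If $\mu=0$, the pairing is non--degenerate at $Q_0$, and $Q_0$ can be deleted from $N$.

Suppose that $\mu\ge1$. For a jet $v$ let $\lambda(v)$ be its coefficient of $q^{-\mu}\e_0$ at $Q_0$. Let $\delta$ be the jet equal to $q^{\mu-1}\e_0$ at $Q_0$ and zero elsewhere. Then $[v,\delta]=\lambda(v)$ and $[\delta,\delta]=0$. Since $m$ is reduced, $\lambda\not\equiv0$ on $V$, and so $\delta\notin V$. Thus
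\[
V'=(V\cap\ker\lambda)+\C\delta
\]
has the same dimension as $V$. We claim that $(\F,V')\in\Theta$.

By (\ref{eq:theta}) there is a non--zero $w\in H^0(\F)$ with jet $v+\delta$, where $v\in V$. The residue theorem gives
\[
0=[v+\delta,v+\delta]=2\,\mathrm{Re}\,\lambda(v).
\]
If $\lambda(v)\ne0$, then $s=1/(i\lambda(v))$ is real. Let $h=\exp(isq^{2\mu-1}/2)$ at $Q_0$ and $h=1$ at the other points of $\supp N$. Then $(h/h^*)v\equiv v+\delta$ modulo $U$, and $(h/h^*)U=U$. So the jet of $w$ lies in $(h/h^*)V$, contrary to (\ref{eq:tests}). Hence $\lambda(v)=0$, which proves the claim.

The same argument applies to $(x,0,\dots)\cdot m$ for every real $x$, with the same $V'$. So $\tau_{(\F,V')}(x,0,\dots)\equiv0$, contrary to Proposition~\ref{prop:tau}(\ref{it:nonzero}). We may therefore assume that $N$ has no real points.

\smallskip
\textbf{Step 3: the conditions have the form (\ref{eq:condI}).}
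Modify $\F$ at the points of $\Gamma_-\cap\supp N$ so that the pairing becomes non--degenerate there. By Hermitian symmetry it is then non--degenerate everywhere. Call the new bundle $\F_0$. As sections of $\F_0$, the elements of $W(m)$ have poles only in $\Gamma_-\cup\{P_0\}$. Let $p_1,\dots,p_r$ be a basis of the space of their principal parts in $\Gamma_-$, and choose $w_l\in W(m)$ with principal part $p_l$.

If $w,w'$ have principal parts $\sum c_lp_l$ and $\sum c'_lp_l$ on $\Gamma\setminus\{P_0\}$, the residue theorem gives
\begin{equation}\label{eq:isotropy}
-2\pi i\Res_{P_0}\langle w,w'\rangle=\sum_l\overline{c_l'}\,\ell_l(w)-\sum_lc_l\,\overline{\ell_l(w')} .
\end{equation}
This vanishes for $w,w'\in W(m)$. Taking $w=w_l$ and $w'=w_j$ shows that $C_{jl}=-\ell_j(w_l)$ is Hermitian. Taking $w'=w_j$ shows that every $w\in W(m)$ satisfies (\ref{eq:condI}). Conversely, (\ref{eq:isotropy}) vanishes for any two solutions of (\ref{eq:condI}). So every solution annihilates $W(m)$ and hence belongs to it.

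\smallskip
\textbf{Step 4: $C\ge0$.}
Let $h$ equal a constant $b>0$ on $\Gamma_+$ and $1$ on $\Gamma_-$. Multiplication by $h/h^*$ multiplies $\ell_j(w)$ by $b$ and $c_l$ by $b^{-1}$, so it replaces $C$ by $b^2C$. By (\ref{eq:tests}) and Lemma~\ref{lem:gram}, $\det(b^2C+M(0))\ne0$ for all $b>0$. As $M(0)$ is positive definite, $C$ is positive semidefinite. This proves (c) for KP--I.

\subsection{Degeneration from smooth curves}

It remains to prove (c)$\Rightarrow$(d). We approximate positive data by line bundles on reducible nodal curves and then open the nodes.

Let $Y$ be a connected nodal curve which has $\Gamma$ as a component, with $P_0$ not a node. We say that a line bundle $\mathcal L$ on $Y$ \emph{realizes} $m$ if $\chi(\mathcal L)=0$ and restriction to $\Gamma$ identifies the sections of $\mathcal L$ over $Y\setminus\{P_0\}$ with the admissible sections over $\Gamma\setminus\{P_0\}$. Let $Y_\epsilon$ be obtained by replacing a small neighbourhood $\xi\eta=0$ of each node by $\xi\eta=\epsilon_a$, with one parameter $\epsilon_a$ for each node. The rest of the curve, including $P_0$ and $\zeta$, is left unchanged.

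\begin{lemma}\label{lem:plumb}
Let $\mathcal L=\OO(D_0)$ realize $m$, where $D_0$ lies in the unchanged part and avoids $P_0$. Let $D_\epsilon\to D_0$ point by point. Then the solutions given by $\OO(D_\epsilon)$ on the smooth curves $Y_\epsilon$ converge to $u_m$, uniformly near each $\vec t$ at which $u_m$ is regular.
\end{lemma}
\begin{proof}
Regard $\epsilon$, the points of the divisor $D$ and the times as holomorphic parameters of a proper flat family. On the central fibre $\mathcal L\otimes E(\vec t)$ has $H^0=H^1=0$. By the semicontinuity and base change theorems \cite[Ch.~10]{GR}, the same holds nearby, and the sections of $\OO(D+P_0)\otimes E(\vec t)$ form a holomorphic line bundle over the parameter space. So the normalized section $\psi$, and with it $u$, is holomorphic in the parameters.
\end{proof}

By a diagonal argument it suffices to treat a sequence of positive data whose solutions tend to $u$, provided the genera of the curves $Y_\epsilon$ stay bounded.

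\smallskip
\textbf{The case of KP--II.}
By Lemma~\ref{lem:factor} and Proposition~\ref{prop:tau} we may assume that each $A_j$ has the form (\ref{eq:factor}). We realize its factors one at a time, starting from the right.

Suppose that a factor acts on the values $v_l,v_{l+1}$ at adjacent marked points $Q_l,Q_{l+1}$ of the $j$-th real cycle, which initially is $\Omega_j$. Attach a copy of $\mathbb{CP}^1$ with coordinate $s$, gluing $s=0$ to $Q_l$ and $s=\infty$ to $Q_{l+1}$. Extend the bundle by $\OO(1)$, so that sections extend uniquely as $v_l+sv_{l+1}$. Replace the arc from $Q_l$ to $Q_{l+1}$ in the $j$-th cycle by the half--line $s>0$, and take $s=a$ and $s=1/b$ as the new marked points. They are in the right order because $ab<1$. In a suitable continuation of the trivialization along $s>0$, the new values are $v_l+av_{l+1}$ and $bv_l+v_{l+1}$, as required. The parity on the $j$-th cycle is unchanged.

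The discarded arc and the half--line $s<0$ form a new cycle. A section which is positive on the arc has exactly one zero on $s<0$, so the parity on the new cycle is odd. Thus each factor increases the arithmetic genus, the degree of the bundle and the number of cycles by one.

Finally, twist the bundle by minus the first $k_j$ marked points of the $j$-th cycle, for each $j$. The resulting bundle $\mathcal L$ realizes $m$ on a curve of arithmetic genus
\[
\tilde g=g+\sum_jk_j(n_j-k_j).
\]
It has odd parity on each of the $\tilde g$ cycles which do not contain $P_0$. Write $\mathcal L=\OO(D_0)$ with $D_0$ real and supported at smooth points other than $P_0$. Take real $\epsilon_a\ne0$, with the signs that join the real half--branches at each node in the same way as the cycles do. Then $Y_\epsilon$ is an $\mathtt M$--curve whose ovals are these $\tilde g+1$ cycles, and $\OO(D_0)$ gives positive data on it. Lemma~\ref{lem:plumb} applies.

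\smallskip
\textbf{The case of KP--I.}
By (\ref{eq:gram}) we may replace $C$ by $C+\varepsilon I$, and then change the basis $p_j$ so that $C=I$. The sections $f_l$, and hence $M$ and its derivatives, depend continuously on the restrictions of the $p_j$ to small circles around their poles. Splitting multiple poles and moving them slightly, we may assume that the $p_j$ have disjoint supports and that $p_j$ has only simple poles $\sigma Q_{ja}$, $a\in[n_j]$. The numbers $n_j$ stay bounded in this approximation. Write $\ell_j=\sum_a\ell_{ja}$, where $\ell_{ja}$ is a non--zero linear form on the fibre of $\F_0$ at $Q_{ja}$.

For each $j$ attach a copy $\Sigma_j$ of $\mathbb{CP}^1$ to $\Gamma$, gluing distinct finite points $s_a$ to the $Q_{ja}$. Attach its mirror image $\overline\Sigma_j$ at the points $\sigma Q_{ja}$, and glue $\infty\in\Sigma_j$ to $\infty\in\overline\Sigma_j$. The result is a real nodal curve $Y$ of arithmetic genus $g+\sum_j(2n_j-1)$.

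Define $\mathcal L$ on $Y$ as follows. On $\Gamma$ its sections are sections $w$ of $\F_0(\sum\sigma Q_{ja})$. On $\Sigma_j$ they are differentials $\eta_j$ with at most simple poles at the nodes. On $\overline\Sigma_j$ they are functions $c_j$. The gluing rules at the three kinds of nodes are
\[
w-c_jp_j\ \text{ is holomorphic at }\sigma Q_{ja},
\]
\[
2\pi i\Res_{s_a}\eta_j=-\ell_{ja}(w),\qquad 2\pi i\Res_\infty\eta_j=-c_j ,
\]
with $c_j$ evaluated at the node in question. For a section over $Y\setminus\{P_0\}$ each $c_j$ is constant. The differential $\eta_j$ is determined by its residues and exists exactly when $\ell_j(w)+c_j=0$. So $\mathcal L$ realizes $m$.

Extend the pairing by $\eta_j(c_j')^*$ on $\Sigma_j$ and by $c_j(\eta_j')^*$ on $\overline\Sigma_j$. The gluing rules make the two residues at each node opposite. We obtain a non--degenerate Hermitian pairing on $\mathcal L$ with values in the dualizing sheaf of $Y$.

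Choose a generic meromorphic section $w$ of $\mathcal L$, namely a ratio of generic sections of two sufficiently ample bundles. It is regular and non--zero at the nodes, and its divisor $D_0$ consists of simple non--real points, no two of them conjugate. The differential $\omega_0=\langle w,w\rangle$ has divisor $D_0+\sigma D_0$ as a section of the dualizing sheaf.

Open conjugate nodes with conjugate parameters. Open each node at $\infty$ by $\xi\xi^*=\epsilon_j>0$, where $\xi$ is a local coordinate on $\Sigma_j$. Then $Y_\epsilon$ is separating. One half is made of $\Gamma_+$ and the $\Sigma_j$, and there are $r$ new ovals $|\xi|^2=\epsilon_j$, which run clockwise as parts of the boundary of this half.

The dualizing sheaf twisted by the polar divisor of $\omega_0$ has $H^1=0$. By base change and averaging, $\omega_0$ extends to a family of differentials $\omega_\epsilon=\omega_\epsilon^*$ with the same polar divisor. The zeros remain simple, so the divisor of $\omega_\epsilon$ is $D_\epsilon+\sigma D_\epsilon$ with $D_\epsilon\to D_0$. On the old ovals $\omega_\epsilon>0$ by continuity. On the new ones
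\[
\omega_\epsilon=-\bigl(|c_j(\infty)|^2+o(1)\bigr)\frac{d\xi}{2\pi i\,\xi}>0 .
\]
Therefore $\OO(D_\epsilon)$, with the pairing $\langle h,h'\rangle=hh'^*\omega_\epsilon$, gives positive data with $r=0$ on $Y_\epsilon$. Lemma~\ref{lem:plumb} applies, and the proof of Theorem~\ref{theo:main} is complete. \qed

\section{Soliton data in $Gr(2,4)$ and comparison with \cite{KW}}\label{sec:example}

The asymptotics of $\tau$ at a fixed time do not detect total non--negativity. Take $[A]\in Gr(2,4)$ with $\Delta_{12},\Delta_{23},\Delta_{34},\Delta_{14}>0$ and $\Delta_{13},\Delta_{24}<0$. The exponents $(\kappa_j+\kappa_l,\kappa_j^2+\kappa_l^2)$ of the four positive terms of (\ref{eq:soltau}) are the vertices of a parallelogram, and those of the two negative terms lie in its interior. Hence at each time $\tau>0$ outside a compact set of the $(x,y)$--plane. By \cite{KW} the solution is singular for $t\ll0$. Corollary~\ref{cor:sol} asserts that this compact singular set is non--empty at every time.

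Here is a direct verification. Let $T_{jl}$ be the absolute values of the six terms of $\tau$, and put
\[
a=\Delta_{12}\Delta_{34},\qquad b=\Delta_{14}\Delta_{23},
\]
\[
a'=(\kappa_2-\kappa_1)(\kappa_4-\kappa_3),\qquad b'=(\kappa_4-\kappa_1)(\kappa_3-\kappa_2).
\]
The Pl\"ucker relations give $\Delta_{13}\Delta_{24}=a+b$ and $(\kappa_3-\kappa_1)(\kappa_4-\kappa_2)=a'+b'$.

The equations $T_{12}=T_{34}$ and $T_{14}=T_{23}$ prescribe $\theta_1-\theta_3$ and $\theta_2-\theta_4$. They have a solution $(x,y)$ for every $t$, since $\kappa_1+\kappa_3\ne\kappa_2+\kappa_4$. At this point we use $T_{13}+T_{24}\ge2\sqrt{T_{13}T_{24}}$ and the Cauchy--Schwarz inequality to get
\[
\tau\le2e^{(\theta_1+\dots+\theta_4)/2}\Bigl(\sqrt{aa'}+\sqrt{bb'}-\sqrt{(a+b)(a'+b')}\Bigr)\le0 .
\]
So $\tau$ has a real zero at every time.

\appendix
\section{The totally nonnegative Grassmannian}

The set $\GT(k,n)$ consists of the points of the real Grassmannian $Gr(k,n)$ represented by a $k\times n$ matrix $A$ of rank $k$ whose maximal minors are all non--negative \cite{Pos}. It is a single point if $k=0$ or $k=n$. For $v\in\R^n$ let $\overline{\var}(v)$ be the largest number of sign changes obtainable by assigning signs to the zero entries of $v$.

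\begin{lemma}\label{lem:GK}\textbf{Sign changes} \cite{GK}, see also \cite[\S1]{Karp}.
A real $k\times n$ matrix $A$ of rank $k$ represents a point of $\GT(k,n)$ if and only if $\overline{\var}(v)\ge k$ for every non--zero $v\in\ker A$.
\end{lemma}

We use this in two ways. First, suppose that no coordinate vanishes identically on $\ker A$. Then the vectors without zero entries are dense in $\ker A$, and it is enough to test them.

Second, let $[A]\in\GT(k,n)$, and let $w\not\equiv0$ be real analytic on an interval, with vector of values $v\in\ker A$ at $n$ ordered points. Then $w$ has at least $k$ zeros, counted with multiplicity. This is clear if $v=0$. Otherwise, consider two consecutive non--zero entries of $v$. The number of zeros of $w$ between the corresponding points is at least the number of intervening zero entries, and its parity is fixed by the two signs. Adding the zero entries at the two ends, we find at least $\overline{\var}(v)$ zeros.

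\begin{lemma}\label{lem:factor}\textbf{Factorization.}
A dense subset of $\GT(k,n)$ is represented by matrices
\begin{equation}\label{eq:factor}
A=(I_k\,|\,0)\,B_1\cdots B_{k(n-k)},
\end{equation}
where each factor changes only two adjacent coordinates, by
\[
(v_l,v_{l+1})\mapsto(v_l+av_{l+1},\ bv_l+v_{l+1}),\qquad a,b>0,\quad ab<1 .
\]
\end{lemma}
\begin{proof}
The factors are totally non--negative matrices, so (\ref{eq:factor}) lies in $\GT(k,n)$. Take all $b=0$, and let the indices $l$ follow a reduced word of the longest Grassmannian permutation. Then (\ref{eq:factor}) parametrizes the totally positive Grassmannian \cite{MR}, which is dense in $\GT(k,n)$ \cite{Pos}. It remains to take the numbers $b$ small and positive.
\end{proof}

\end{document}
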